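\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\SAMP}{\mathrm{Samp}}
\newcommand{\MQ}{\mathrm{MQ}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\Dyes}{\mathcal{D}_{\mathrm{yes}}}
\newcommand{\Dno}{\mathcal{D}_{\mathrm{no}}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calR}{\mathcal{R}}

\title{Nearly tight bounds for monotonicity testing at every sparsity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
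\maketitle

\begin{abstract}
Chen, De, Huang, Li, Nadimpalli, Servedio and Yang showed that monotonicity of a function
$f:\zo^n\to\zo$ with $N$ satisfying assignments can be tested to relative error $\eps$ with
$O(\log(N)/\eps)$ samples and queries. The best adaptive lower bound has been $(\log N)^{1-c}$,
for a value of $\eps$ that depends on $c>0$. We prove the optimal lower bound
$\Omega(\log(N)/\eps)$, for $N\le 2^{(1-\Omega(1))n}$ and $N^{-1+\Omega(1)}\le\eps\le\eps_0$.

We then remove the assumption that $f$ is sparse. With a new algorithm and a second lower bound,
we show that for all $N\le 2^n$ the adaptive complexity is
\[
\frac1\eps\cdot\min\Big\{\log N,\ \sqrt{n\log(2^{n+1}/N)}\Big\}
\]
up to logarithmic factors. The case $N=2^n$ is monotonicity testing in the standard model. There
we obtain a lower bound of $\Omega(\sqrt n/(\eps\log n))$ and an upper bound of
$O(\sqrt n\log^{3/2}(2/\eps)/\eps)$. The previous bounds were $\Omega(n^{1/2-c})$ and
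$\tilde O(\sqrt n/\eps^2)$.
\end{abstract}

\section{Introduction}\label{sec:intro}

Monotonicity is among the oldest problems in Boolean function property testing \cite{GGLRS}. For
$f:\zo^n\to\zo$, let $\dist(f)$ be the least number of values of $f$ that must be changed to make
it monotone. In the \emph{standard model}, a tester has a membership oracle $\MQ(f)$ and must
distinguish, with probability at least $2/3$, monotone functions from functions with
$\dist(f)\ge\eps2^n$.

\medskip\noindent{\bf Relative-error testing.}
This requirement is vacuous for functions with few satisfying assignments. Chen et al.~\cite{CDH}
therefore introduced the \emph{relative-error model}, in which the tester must reject as soon as
$\dist(f)\ge\eps N$, where $N=|f^{-1}(1)|$ is the \emph{sparsity} of $f$. Besides $\MQ(f)$, it may
call an oracle $\SAMP(f)$ that returns a uniform element of $f^{-1}(1)$. They gave a tester that
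makes $O(\log(N)/\eps)$ calls. For constant $\eps$ and $N\le2^{\alpha_0n}$ with $\alpha_0<1$, they
proved lower bounds of $\tilde\Omega(\log N)$ for non-adaptive testers and
$\tilde\Omega((\log N)^{2/3})$ for adaptive ones. Chen, Chen, Cui, Pires and Stockwell \cite{CCC}
raised the latter to $\Omega((\log N)^{1-c})$ for every $c>0$, with a distance parameter that
shrinks with $c$.

\medskip\noindent{\bf Motivation.}
These results leave three questions. Is $\log N$ the right adaptive complexity for a fixed $\eps$?
What is the right dependence on $\eps$? And how does the complexity pass from about $n$, at
$N=2^{0.99n}$, to about $\sqrt n$, at $N=2^n$? We answer the first question up to a constant
factor, and the other two up to logarithmic factors.

\subsection{Our results}

Our bounds are expressed in terms of
\[
\kappa=\kappa(n,N):=\min\Big\{\log N,\ \sqrt{n\log(2^{n+1}/N)}\Big\},\qquad 2\le N\le 2^n .
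\]

\noindent{\bf Upper bound:} Our algorithm improves on that of \cite{CDH} when $f$ is not
exponentially sparse.

\begin{theorem}[Testing algorithm]\label{thm:upper}
There is a one-sided adaptive $\eps$-relative-error tester for monotonicity which is not given $N$
and which, with probability at least $0.99$, makes
\[
O\bigg(\min\bigg\{\frac{\log N}{\eps},\
\frac{\log(2/\eps)}{\eps}\sqrt{n\log\frac{2^{n+1}}{\eps N}}\bigg\}\bigg)
=O\Big(\frac{\kappa}{\eps}\log^{3/2}\frac2\eps\Big)
\]
calls to $\SAMP(f)$ and $\MQ(f)$.
\end{theorem}

\noindent{\bf Lower bounds:} As in \cite{CDH}, our lower bounds hold even if the sparsity is known
approximately. An \emph{$(N,\eps)$-tester} is a two-sided adaptive $\eps$-relative-error
monotonicity tester that is given $N$ and has to be correct only when
$N/C_0\le|f^{-1}(1)|\le C_0N$, where $C_0$ is a suitable absolute constant. In all lower bounds,
$N$ is assumed to exceed an absolute constant.

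\begin{theorem}[Optimal lower bound for sparse functions]\label{thm:sparse}
For every constant $\alpha_0<1$ there is an $\eps_0>0$ such that, if $N\le2^{\alpha_0n}$ and
$2/N\le\eps\le\eps_0$, then every $(N,\eps)$-tester makes $\Omega(\log(\eps N)/\eps)$ oracle calls.
\end{theorem}

So for such $N$ the complexity is $\Theta(\log(N)/\eps)$ whenever
$N^{-1+\Omega(1)}\le\eps\le\eps_0$.

\begin{theorem}[Lower bound for every sparsity]\label{thm:all}
There is an absolute constant $\eps_0>0$ such that, if $N\le2^n$ and $N^{-0.99}\le\eps\le\eps_0$,
then every $(N,\eps)$-tester makes
\[
\Omega\Big(\frac{\kappa}{\eps\log\log N}\Big)
\]
oracle calls. If in addition $\eps\le\eps_0\kappa/\log N$, then it makes $\Omega(\kappa/\eps)$ calls.
\end{theorem}

The exponent $0.99$ can be replaced by any constant less than $1$.

\medskip\noindent{\bf The standard model:} At $N=2^n$ we have $\kappa=\sqrt n$, and both bounds are
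new there too.

\begin{corollary}\label{cor:standard}
There is an absolute constant $\eps_0>0$ such that, for $2^{-0.99n}\le\eps\le\eps_0$, the adaptive
query complexity of $\eps$-testing monotonicity in the standard model is
\[
\Omega\Big(\frac{\sqrt n}{\eps\log n}\Big)\qquad\text{and}\qquad
O\Big(\frac{\sqrt n}{\eps}\log^{3/2}\frac2\eps\Big).
\]
The lower bound allows two-sided error, and improves to $\Omega(\sqrt n/\eps)$ for
$\eps\le\eps_0/\sqrt n$. The upper bound is achieved with one-sided error.
\end{corollary}

It follows that adaptivity saves a polynomial factor in the standard model. For a suitable
$\eps=\Theta(1/\sqrt n)$ our tester makes $O(n\log^{3/2}n)$ queries, while non-adaptive testers
need $\Omega(n^{3/2})$ (Proposition~\ref{prop:nonadaptive}).

\subsection{Technical overview}

\paragraph{Upper bound.}
Consider the dense case, where about $w=\sqrt n$ layers matter. Start from a violating edge and
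repeatedly double its length, extending it up or down at random. Either it is still a violation
at length $w$, which is the best case for a path tester, or at some length $2^j$ we see the
pattern $0,1,0$ or $1,0,1$. In the second case the violation is adjacent to a pair on which $f$
rises from $0$ to $1$. Binary search on a random chain typically finds such a pair $w/2^j$ times
more often than blind sampling does, which makes up for the violation being short.

Our tester therefore runs a binary search, and at each scale takes fresh random steps away from
the current pair. Some rising pairs are hard to reach by binary search, but these can be charged
to nearby violations. The directed isoperimetric inequality of \cite{KMS} then lets us discard
them. It also shows that the search can be stopped after $O(\log(2/\eps))$ steps on average.

\paragraph{Lower bounds.}
Following \cite{BB,CWX,CCC}, we divide part of the cube into mutually incomparable cells. A
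yes-function is a random constant on each cell, and a no-function also depends on a secret
variable $x_s$. To see a difference, a tester must query two points of one cell that disagree on
$x_s$. The cells of a Talagrand DNF constrain only the $1$'s of a point, which an adaptive tester
can exploit. The constructions of \cite{CWX,CCC} counter this by alternating terms and clauses,
and lose a constant fraction of the cube at each alternation.

We use a single level, in which a cell fixes \emph{all} the bits in a hidden set $S$, zeros as well
as ones. The difficulty is to make different patterns $x_S$ incomparable while keeping a constant
fraction of the points. On two adjacent layers it suffices to keep the points for which $|x_S|$ is
even, and this gives Theorem~\ref{thm:sparse}. On many layers we replace each term of the Talagrand
DNF by a threshold gate $|x_S|\ge3|S|/4$. Since the threshold is far out in the tail, a point that
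satisfies the gate does so \emph{with equality} with constant probability, and distinct patterns of
equal weight are incomparable. This gives Theorem~\ref{thm:all}. In both cases a fixed set of $q$
queries is so unlikely to do well that we can take a union bound over all $2^q$ branches of an
adaptive tester.

\subsection{Related work}

In the standard model, the edge tester of \cite{GGLRS} makes $O(n/\eps)$ queries and the path
tester of Khot, Minzer and Safra \cite{KMS} makes $\tilde O(\sqrt n/\eps^2)$. Both are
non-adaptive. Adaptive lower bounds of $\tilde\Omega(n^{1/4})$, $\tilde\Omega(n^{1/3})$ and
$\Omega(n^{1/2-c})$ were proved in \cite{BB}, \cite{CWX} and \cite{CCC} respectively, the last with
$\eps$ depending on $c$. A bound of $\tilde\Omega(\sqrt n)$ was known for non-adaptive testers
\cite{FLN,CWX} and for constantly many rounds of adaptivity \cite{CCC}.

Several of our ingredients come from earlier work. Binary search along random paths was used for
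monotonicity testing in \cite{BB,CS}, and for unateness testing in \cite{CW}. We take multiplexers
from \cite{CWX}, the single secret variable and its ``dangerous sets'' from \cite{CCC}, and
two-layer functions and the simulation of samples by queries from \cite{CDH}. Fixing the weight of a
hidden set of variables appears in the tolerant testing lower bound of \cite{PRW}. The parity
construction is close in spirit to the junta lower bound of Chockler and Gutfreund \cite{CG}, and
its analysis uses the coin-revealing argument from the sampling lemma of Karger, Klein and Tarjan
\cite{KKT}.

\subsection{Future work}

Our bounds are not tight up to constants everywhere. For constant $\eps$ in the standard model,
the answer lies between $\sqrt n/\log n$ and $\sqrt n$, and we do not know where. We also do not
know whether the factor $\log^{3/2}(2/\eps)$ can be removed for dense functions, and we have not
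determined the complexity for $\eps=N^{-1+o(1)}$.

\section{Preliminaries}\label{sec:prelims}

Logarithms written $\log$ are to base $2$. We write $|x|$ for the Hamming weight of $x$, $x_S$ for
its restriction to $S\subseteq[n]$, $\preceq$ for the coordinatewise order, and
$b_\ell:=\binom n\ell$. A \emph{chain} always means a maximal chain $C_0\prec\dots\prec C_n$. An
edge $(x,y)$ of the cube with $x\prec y$ is \emph{violating} if $f(x)=1$ and $f(y)=0$. A tester is
\emph{one-sided} if it never rejects a monotone function. Since $\dist(f)\le|f^{-1}(1)|$, we assume
$\eps\le1$.

We use two known results, both only for the upper bound. The first is Theorem~1.9 of \cite{KMS},
as sharpened by Pallavoor, Raskhodnikova and Waingarten \cite{PRW}.

\begin{theorem}[\cite{KMS,PRW}]\label{thm:kms}
There is an absolute constant $c_0\in(0,1)$ such that the following holds for every
$f:\zo^n\to\zo$. Assign each violating edge arbitrarily to one of its endpoints, and let $d(z)$ be
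the number of edges assigned to $z$. Then $\sum_z\sqrt{d(z)}\ge c_0\,\dist(f)$.
\end{theorem}

\begin{theorem}[\cite{CDH}]\label{thm:cdh}
There are two one-sided $\eps$-relative-error monotonicity testers that are not given $N$. The
first (the edge tester) makes $O(n/\eps)$ calls. The second, given $\delta\in(0,1/2)$, makes
$O((\log N+\log(1/\delta))/\eps)$ calls with probability at least $1-\delta$.
\end{theorem}

\section{An algorithm for relative-error monotonicity testing}\label{sec:upper}

In this section we prove Theorem~\ref{thm:upper}. Throughout, $A:=f^{-1}(1)$, $N:=|A|$ and
$\mu:=N/2^n$.

\subsection{Finding the relevant layers}

Let $B_K$ be the set of points whose weight is within $K$ of $n/2$, and let $\calE_K$ be the set of
violating edges whose lower endpoint lies in $B_K$. We call $K$ \emph{adequate} if every assignment
of the edges of $\calE_K$ to endpoints has $\sum_z\sqrt{d(z)}\ge c_0\eps N/2$.

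\begin{claim}\label{clm:adequate}
Suppose $\dist(f)\ge\eps N$. Then $K$ is adequate if either (i) $|\zo^n\setminus B_K|\le\eps N/2$,
or (ii) $|A\setminus B_K|\le c_0\eps N/(2\sqrt n)$.
\end{claim}

\begin{proof}
For (i), change $f$ to $0$ below $B_K$ and to $1$ above $B_K$. The new function has distance at
least $\eps N/2$, and all its violating edges belong to $\calE_K$. Apply Theorem~\ref{thm:kms} to
it. For (ii), assign every violating edge outside $\calE_K$ to its lower endpoint. This adds at
most $\sqrt n\,|A\setminus B_K|$ to the sum, and we apply Theorem~\ref{thm:kms} to $f$.
\end{proof}

\begin{lemma}\label{lem:K}
With $O(\sqrt n/\eps)$ oracle calls, and without knowing $N$, one can compute a number
$K\ge\sqrt n$ such that $\E[K]=O(\sqrt{n\log(2/(\eps\mu))})$. If $\dist(f)\ge\eps N$, then $K$ is
adequate with probability at least $0.98$.
\end{lemma}

\begin{proof}
Query the first $\lceil\sqrt n\rceil$ points of an infinite sequence of independent uniform points.
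Let $G$ be the index of the first point of the sequence that lies in $A$. If
$G\le\lceil\sqrt n\rceil$, put $K:=\sqrt{n\ln(400G/\eps)}$. Otherwise draw
$r:=\lceil10\sqrt n/(c_0\eps)\rceil$ samples, and let $K\ge\sqrt n$ be least such that $B_K$
contains them all.

In the first case Hoeffding's inequality gives $|\zo^n\setminus B_K|\le\eps2^n/(200G)$. So (i)
holds unless $G<1/(100\mu)$, an event of probability at most $0.01$. In the second case (ii) fails
with probability at most $(1-c_0\eps/(2\sqrt n))^r\le e^{-5}<0.01$.

By Jensen's inequality and $\E[G]=1/\mu$, the first case contributes at most
$\sqrt{n\ln(400/(\eps\mu))}$ to $\E[K]$. The second case has probability at most
$e^{-\mu\sqrt n}$. A sample lies outside $B_{K'}$ with probability at most $2e^{-2K'^2/n}/\mu$, so
this case contributes $O(e^{-\mu\sqrt n}\sqrt{n\log(2n/(\eps\mu))})$. This is within the stated
bound: if $\mu\le n^{-1/4}$ then $\log n=O(\log(1/\mu))$, and otherwise
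$e^{-\mu\sqrt n}\sqrt{\log n}=O(1)$.
\end{proof}

\subsection{The tester}

If $K>n/100$, the edge tester already makes only $O(K/\eps)$ calls. So assume
$\sqrt n\le K\le n/100$, and set
\[
h:=\lfloor\log(n/K)\rfloor,\qquad w:=2^h\le K,\qquad
\pi_j:=\frac1{1+\eps2^{(h-j)/2}}\quad(0\le j<h).
\]
A \emph{$j$-pair} is a pair $(u,v)$ with $u\prec v$ and $|v|=|u|+2^j$. It is \emph{falling} if
$f(u)>f(v)$ and \emph{rising} if $f(u)<f(v)$. A chain through a $(j+1)$-pair splits it into two
$j$-pairs, its \emph{halves}. Exactly one half of a rising pair is rising, and exactly one half of
a falling pair is falling. The \emph{pair test at scale $j$} draws $x$ from $\SAMP(f)$, queries a
uniform $y$ such that $(x,y)$ is a $j$-pair, and rejects if $f(y)=0$. Here and below, a step that
asks for a point in a nonexistent layer is skipped.

\begin{mdframed}
\begin{center}\textbf{Algorithm 1}: One trial of the tester\end{center}
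\noindent\textbf{Input}: $n$, $\eps$, $K$, and the oracles $\MQ(f)$ and $\SAMP(f)$.
\begin{enumerate}
\item Run the pair test at scale $h$.
\item Run the pair test at a scale $j\in\{0,\dots,h\}$ chosen with probability proportional to
$2^{-j/4}$.
\item Draw $x$ from $\SAMP(f)$, a uniform chain $C$ through $x$, and a uniform $\xi\in[0,1]$. Set
$(u,v):=(C_{|x|-w},x)$. If this pair is rising, then for $j=h-1,h-2,\dots,0$, as long as
$\xi\le\pi_j$:
\begin{enumerate}
\item Replace $(u,v)$ by its rising half on $C$.
\item \emph{Probe} $(u,v)$: using fresh randomness, query a uniform $v'\succ v$ of weight
$|v|+2^j$ and a uniform $u'\prec u$ of weight $|u|-2^j$. Reject if $f(v')=0$ or $f(u')=1$.
\end{enumerate}
\end{enumerate}
\end{mdframed}

A trial rejects only when it has found a violation of monotonicity. Its expected number of calls
is $O(1+\sum_j\pi_j)=O(\log(2/\eps))$.

\begin{lemma}\label{lem:trial}
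If $K$ is adequate, then Algorithm 1 rejects with probability $\Omega(\eps/K)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:upper} assuming Lemma~\ref{lem:trial}]
Compute $K$ by Lemma~\ref{lem:K}. Then run $O(K/\eps)$ trials, or $O(1)$ copies of the edge tester
if $K>n/100$. This one-sided tester rejects every $f$ with $\dist(f)\ge\eps N$ with probability at
least $0.97$. Its expected number of calls is $O(\E[K]\log(2/\eps)/\eps)$, so by Markov's
inequality it meets the second bound in the minimum with probability at least $0.99$.

Two runs of the second tester of Theorem~\ref{thm:cdh}, with $\delta=1/200$, have error at most
$1/9$ and meet the first bound with probability at least $0.99$. Alternate the calls of the two
procedures, and return the answer of the first to finish. The error is at most $0.03+1/9<1/3$.
\end{proof}

\begin{proof}[Proof of the upper bound in Corollary~\ref{cor:standard} assuming Lemma~\ref{lem:trial}]
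Let $K:=\sqrt{n\ln(4/\eps)}$. If $K>n/100$, use the edge tester of \cite{GGLRS}. Otherwise, suppose
$\dist(f)\ge\eps2^n=\eps'N$, where $\eps':=\eps/\mu$. By Claim~\ref{clm:adequate}(i), $K$ is
adequate for the parameter $\eps'$. Running Algorithm 1 with $\eps\le\eps'$ in place of $\eps'$
only increases the $\pi_j$, so it rejects with probability $\Omega(\eps'/K)$.

Each of its three steps uses one sample. Replace that sample by a uniform point of the cube, and
skip the step if $f$ is $0$ there. The rejection probability is now
$\Omega(\mu\eps'/K)=\Omega(\eps/K)$. Run $O(K/\eps)$ trials, stopping and accepting if the number of
queries exceeds a large constant times $K\log(2/\eps)/\eps$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:trial}}

Within $3K$ layers of the middle we have $b_{\ell+1}/b_\ell=e^{\pm O(K/n)}$. Since $w\le n/K$,
\begin{equation}\label{eq:flat}
b_\ell=\Theta(b_{\ell'})\qquad\text{whenever }\ell,\ell'\in[n/2-3K,\,n/2+3K]
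\text{ and }|\ell-\ell'|\le2w.
\end{equation}
Let $C$ be a uniform chain. The \emph{mass} of a $j$-pair is
\[
\omega(u,v):=b_{|u|}\cdot\Pr[u,v\in C].
\]
This is the probability that a uniform upward step of length $2^j$ from $u$ ends at $v$. The
probability that a downward step from $v$ ends at $u$ is $b_{|v|}\Pr[u,v\in C]$, which is
$\Theta(\omega(u,v))$ when $u,v\in B_{3K}$. Let $F_j$ be the total mass of all falling $j$-pairs.
The pair test at scale $j$ rejects with probability exactly $F_j/N$.

For $j<h$, let $\calR_j$ be the set of rising $j$-pairs with both points in $B_{2K}$. For
$P=(u,v)\in\calR_j$ we define three quantities.
\begin{itemize}
\item $\beta(P)$ is the probability that a probe of $P$ rejects. By the preceding paragraph,
\begin{equation}\label{eq:beta}
\beta(P)=\Theta\bigg(\sum_{z:\,(v,z)\text{ a falling $j$-pair}}\omega(v,z)
+\sum_{z:\,(z,u)\text{ a falling $j$-pair}}\omega(z,u)\bigg).
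\end{equation}
\item $\nu(P)$ is the probability that the binary search in Step 3 would visit $P$ if it were run
to the end, ignoring $\xi$ and the probes. Note that $\sum_{P\in\calR_j}\nu(P)\le1$.
\item $\sigma(P)$ is the probability that $P$ is \emph{tangled} on a uniform chain $C$ through $P$.
This means that the sequence $f(C_{|u|+i2^j})$, $-2^{h-j}\le i\le2^{h-j}$, fails to be
non-decreasing.
\end{itemize}

The lemma follows from the next three claims.

\begin{claim}\label{clm:few}
For every $j<h$, we have $\sum_{P\in\calR_j}\omega(P)\big(\sigma(P)+\beta(P)\big)=O(F_j)$.
\end{claim}

\begin{claim}\label{clm:visit}
If $P\in\calR_j$ and $\sigma(P)\le1/2$, then $\nu(P)=\Omega(2^{h-j}\omega(P)/N)$.
\end{claim}

\begin{claim}\label{clm:key}
If $K$ is adequate, then for every function $\gamma:\bigcup_{j<h}\calR_j\to[0,\infty)$,
\[
\eps N=O\bigg(\frac nwF_h+\sum_{j<h}\sum_{P\in\calR_j}\omega(P)
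\Big(\gamma(P)+\frac n{2^j}\cdot\frac{\beta(P)}{1+\gamma(P)}\Big)\bigg).
\]
\end{claim}

\begin{proof}[Proof of Lemma~\ref{lem:trial} assuming the claims]
Call $P\in\calR_j$ \emph{good} if $\sigma(P)\le1/2$ and $\beta(P)\le2^{-j/2}/4$, and \emph{bad}
otherwise. By Claim~\ref{clm:few}, the bad pairs in $\calR_j$ have total mass $O(2^{j/2}F_j)$. By
Claim~\ref{clm:visit} and $\sum\nu(P)\le1$, the good ones have total mass $O(2^{j-h}N)$. Let
$G_j:=\sum_{\text{good }P\in\calR_j}\omega(P)\beta(P)$.

Fix $x$, $C$ and $\xi$ in Step 3. This determines the pairs to be probed, at most one at each
scale, and the probes are independent. The values $\beta(P)$ of the good pairs among them sum to
some $\Sigma\le\sum_j2^{-j/2}/4<1$, so the step rejects with probability at least
$1-e^{-\Sigma}\ge\Sigma/2$. Averaging, Step 3 rejects with probability at least
$\frac12\sum_j\pi_j\sum_{\text{good }P\in\calR_j}\nu(P)\beta(P)$. Using Claim~\ref{clm:visit} and
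taking Steps 1 and 2 into account, the rejection probability $p$ of the trial satisfies
\begin{equation}\label{eq:reject}
pN=\Omega\Big(F_h+\sum_{j<h}2^{-j/4}F_j+\sum_{j<h}\pi_j2^{h-j}G_j\Big).
\end{equation}

Let $\delta\in(0,1)$ be a small constant, and apply Claim~\ref{clm:key} with
\[
\gamma(P):=\begin{cases}
\sqrt n\,2^{-3j/4}&\text{if $P\in\calR_j$ is bad,}\\
\delta\eps\,2^{(h-j)/2}&\text{if $P\in\calR_j$ is good.}
\end{cases}
\]
By the bound on their mass and Claim~\ref{clm:few}, the bad pairs in $\calR_j$ contribute
\[
O\Big(\sqrt n\,2^{-3j/4}\cdot2^{j/2}F_j+\frac n{2^j}\cdot\frac{2^{3j/4}}{\sqrt n}F_j\Big)
=O\big(\sqrt n\,2^{-j/4}F_j\big).
\]
For good $P\in\calR_j$ we have $1/(1+\gamma(P))\le\pi_j/\delta$, so the good pairs contribute
\[
O\Big(\delta\eps N2^{-(h-j)/2}+\frac n{\delta w}\,\pi_j2^{h-j}G_j\Big).
\]
Sum over $j$ and use \eqref{eq:reject}, $\sqrt n\le K$ and $n/w\le2K$. This gives
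$\eps N=O(\delta\eps N+KpN/\delta)$, with an implied constant independent of $\delta$. For a small
enough constant $\delta$ we conclude that $p=\Omega(\eps/K)$.
\end{proof}

\subsection{Proofs of claims}

\begin{proof}[Proof of Claim~\ref{clm:few}]
The sum $\sum_P\omega(P)\sigma(P)$ is the expectation, over a uniform chain $C$, of the sum of
$b_{|u|}$ over the pairs $(u,v)\in\calR_j$ that lie on $C$ and are tangled on it. Likewise, $F_j$ is
the expected sum of $b_{|u|}$ over the falling $j$-pairs $(u,v)$ on $C$.

Fix $C$ and a residue class of layers modulo $2^j$. Along this class, rising and falling $j$-pairs
alternate. If $P$ is tangled, then the falling pair immediately before it or the one immediately
after it lies in the window that defines tangling. Charge $P$ to that pair. Each falling pair is
charged at most twice, and the binomial coefficients involved are comparable by \eqref{eq:flat}.
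Hence $\sum_P\omega(P)\sigma(P)=O(F_j)$.

The pairs of $\calR_j$ that contain a given point have total mass $O(1)$. So multiplying
\eqref{eq:beta} by $\omega(P)$ and summing counts the mass of each falling $j$-pair with
coefficient $O(1)$. Hence $\sum_P\omega(P)\beta(P)=O(F_j)$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:visit}]
If $C$ is a chain with $C_\ell\in A$, then Step 3 selects $x=C_\ell$ and the chain $C$ with
probability $b_\ell/(N\cdot n!)$. Suppose that $P=(u,v)$ lies on $C$ and is not tangled on it, and
let $\ell=|u|+i2^j$ with $1\le i\le2^{h-j}$. Then $f(C_\ell)=1$ and $f(C_{\ell-w})=0$, and $P$ is
the only rising $j$-pair of its residue class between these two points. So the search that starts
from $x=C_\ell$ visits $P$. There are at least $n!\,\omega(P)/(2b_{|u|})$ such chains, each with
$2^{h-j}$ choices of $\ell$, and $b_\ell=\Theta(b_{|u|})$ by \eqref{eq:flat}.
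\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:key}]
Extend $\gamma$ by zero to all other pairs. For an edge $e=(x_0,y_0)\in\calE_K$, consider the
following \emph{doubling process}. For $j=0,\dots,h-1$, choose $a_j\in\{\downarrow,\uparrow\}$
uniformly and independently.
\begin{itemize}
\item If $a_j={\downarrow}$, let $x_{j+1}\prec x_j$ be uniform of weight $|x_j|-2^j$, and set
$y_{j+1}:=y_j$ and $P_j:=(x_{j+1},x_j)$.
\item If $a_j={\uparrow}$, let $y_{j+1}\succ y_j$ be uniform of weight $|y_j|+2^j$, and set
$x_{j+1}:=x_j$ and $P_j:=(y_j,y_{j+1})$.
\end{itemize}
Then $(x_j,y_j)$ and $P_j$ are $j$-pairs, and all these points lie in $B_{2K}$. Let $\tau\le h$ be
the largest index such that $(x_0,y_0),\dots,(x_\tau,y_\tau)$ are all falling. If $\tau<h$, then
$P_\tau\in\calR_\tau$. By convention, $\gamma(P_h):=0$. We write $\Pr_e$ and $\E_e$ for the process
started at $e$.

\medskip\noindent\emph{Step 1: applying adequacy.}
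For $e=(x,y)\in\calE_K$ put
\[
\lambda(x):=\E_e\Big[\sum_{j:\,a_j=\downarrow}\gamma(P_j)\Big],\qquad
\lambda(y):=\E_e\Big[\sum_{j:\,a_j=\uparrow}\gamma(P_j)\Big].
\]
The first expression depends only on $x$ and the second only on $y$. No point is both a lower and
an upper endpoint of violating edges, so $\lambda$ is well defined. Set $\lambda:=0$ elsewhere.

Fix $P=(u,v)\in\calR_j$ and directions $a_0,\dots,a_j$ with $a_j={\downarrow}$. Only lower
endpoints $x$ in one particular layer $\ell$ can lead to $P_j=P$, and $|u|\le\ell\le|u|+w$. Summed
over all $x$ in that layer, the probability of this is $b_\ell\Pr[u,v\in C]=O(\omega(P))$. The case
$a_j={\uparrow}$ is symmetric. Therefore
\begin{equation}\label{eq:lambda}
\sum_z\lambda(z)=O\Big(\sum_{j<h}\sum_{P\in\calR_j}\omega(P)\gamma(P)\Big).
\end{equation}

For an integer $d\ge0$ and a real $\lambda\ge0$ we have $\sqrt d\le\lambda+d/(1+\lambda)$. Indeed,
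for $d\ge1$ we have $(1+\lambda)+d/(1+\lambda)\ge2\sqrt d\ge\sqrt d+1$. Assign each edge of
$\calE_K$ to an endpoint with the larger value of $\lambda$. Since $K$ is adequate,
\begin{equation}\label{eq:dual}
\frac{c_0\eps N}2\le\sum_z\lambda(z)+\sum_{(x,y)\in\calE_K}\frac2{1+\lambda(x)+\lambda(y)}
\le\sum_z\lambda(z)+2\sum_{e\in\calE_K}\E_e\Big[\frac1{1+\gamma(P_\tau)}\Big].
\end{equation}
The last step uses $\lambda(x)+\lambda(y)\ge\E_e[\gamma(P_\tau)]$ and Jensen's inequality.

\medskip\noindent\emph{Step 2: reversing the process.}
We show that for every $j\le h$ and every falling $j$-pair $(x,y)$,
\begin{equation}\label{eq:reverse}
\sum_{e\in\calE_K}\Pr\nolimits_e\big[\tau\ge j,\ (x_j,y_j)=(x,y)\big]
=O\Big(\frac n{2^j}\,\omega(x,y)\Big).
\end{equation}
We may assume $x,y\in B_{2K}$. The process can be generated by choosing a uniform chain $C$ through
$e$ and reading all its points off $C$. A given chain through $e$ is chosen with probability
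$(n-|x_0|)b_{|x_0|}/n!$, which is $O(nb_{|x|}/n!)$ for every $e$ that contributes to the sum.

Fix a chain through $x$ and $y$. There are $n!\,\omega(x,y)/b_{|x|}$ of these. On the event in
\eqref{eq:reverse}, for each $i<j$ the pair $(x_i,y_i)$ is the unique falling half of
$(x_{i+1},y_{i+1})$. So the chain determines both $e$ and $a_0,\dots,a_{j-1}$. These directions have
probability $2^{-j}$, and \eqref{eq:reverse} follows.

\medskip\noindent\emph{Step 3: conclusion.}
Summing \eqref{eq:reverse} with $j=h$ gives $\sum_e\Pr_e[\tau=h]=O(nF_h/w)$. Now let
$P=(u,v)\in\calR_j$. If $\tau=j$ and $P_j=P$, there are two possibilities. Either $(x_j,y_j)$ is a
falling pair $(v,z)$ and the next step goes down from $v$ to $u$, or it is a falling pair $(z,u)$
and the next step goes up from $u$ to $v$. In both cases that step has conditional probability
$O(\omega(P))$. So by \eqref{eq:reverse} and \eqref{eq:beta},
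\[
\sum_{e\in\calE_K}\Pr\nolimits_e[\tau=j,\ P_j=P]=O\Big(\frac n{2^j}\,\omega(P)\beta(P)\Big).
\]
Substituting these two bounds and \eqref{eq:lambda} into \eqref{eq:dual} proves the claim.
\end{proof}

\section{Some general results on lower bounds}\label{sec:general}

This section contains the steps that are common to our two lower bounds.

\subsection{Choosing the layers}

Let $k=n/2+t$ be an integer with $\sqrt n\le t\le n/10$. From now on $w:=\lfloor n/t\rfloor$, so
that $10\le w\le\sqrt n$. Let $T(n,k):=\sum_{\ell\ge k}b_\ell$. The ratio
$b_{\ell+1}/b_\ell=(n-\ell)/(\ell+1)$ is $e^{-\Theta(t/n)}$ for $k\le\ell\le k+2w$, and it is
decreasing in $\ell$. Hence
\begin{equation}\label{eq:layers}
b_\ell=\Theta\big(T(n,k)/w\big)\qquad\text{for }k\le\ell\le k+2w.
\end{equation}
Since $b_k=\Theta(2^n/\sqrt n)\,e^{-\Theta(t^2/n)}$, we also get
$\log(2^{n+1}/T(n,k))=\Theta(t^2/n)$.

Now let $N\le2^n$ be given. If $N\ge T(n,\lfloor3n/5\rfloor)$, we choose $k$ in the above range with
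$T(n,k)=\Theta(N)$. This is possible because consecutive values of $T(n,\cdot)$ differ by a constant
factor and the largest is $\Theta(2^n)$. Then $\log N=\Theta(n)$ and $\kappa=\Theta(t)$.

Otherwise $\kappa=\Theta(\log N)$, and we choose $n'\le n$ with
$T(n',\lfloor3n'/5\rfloor)=\Theta(N)$. As in \cite{CDH}, a function $f'$ of $n'$ variables can be
padded to $f'\wedge x_{n'+1}\wedge\dots\wedge x_n$. Padding preserves the sparsity and $\dist$, and
the oracles for the padded function can be simulated from those for $f'$. So it suffices to prove
the lower bound in dimension $n'$, with $k=\lfloor3n'/5\rfloor$, and we rename $n'$ as $n$. In both
cases we may therefore assume
\begin{equation}\label{eq:params}
T(n,k)=\Theta(N),\qquad n=\Theta(\log N),\qquad t=\Theta(\kappa).
\end{equation}

\subsection{Distributions $\Dyes$ and $\Dno$}

\begin{definition}\label{def:mux}
A \emph{multiplexer with $L$ groups} is a map $\Gamma$ that sends each $x\in\zo^n$ to $0^*$, to
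$1^*$, or to a label $(j,u)$ with $j\in[L]$, subject to the following conditions.
\begin{enumerate}
\item $\Gamma(x)=0^*$ if $|x|<k$, and $\Gamma(x)=1^*$ if $|x|>k+w$.
\item If $x\prec y$, $\Gamma(x)\ne0^*$ and $\Gamma(y)\ne1^*$, then $\Gamma(x)=\Gamma(y)$.
\end{enumerate}
The points with a given label $(j,u)$ form a \emph{cell}, and the cells with a given $j$ form
\emph{group $j$}.
\end{definition}

Fix a distribution over multiplexers, a set $V\subseteq[n]$, and a multiple $\eta\in(0,1]$ of $1/L$.
Draw $\Gamma$, and an independent uniform bit $g(j,u)$ for each cell.
\begin{itemize}
\item A function $f\sim\Dyes$ is $0$ where $\Gamma=0^*$, is $1$ where $\Gamma=1^*$, and equals
$g(\Gamma(x))$ elsewhere.
\item For $f\sim\Dno$ we also draw, independently, a uniform $s\in V$ and a uniform $J\subseteq[L]$
of size $\eta L$. The function is as before, except that $f(x)=g(\Gamma(x))\oplus x_s$ on the groups
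in $J$.
\end{itemize}
By Definition~\ref{def:mux}, every function in the support of $\Dyes$ is monotone. By
\eqref{eq:layers}, the layers above $k+w$ contain $\Omega(T(n,k))$ points, so every function in
either support has sparsity $\Theta(N)$. This fixes the constant $C_0$.

For a set $Q$ of points, let $D_j(Q)$ be the set of $i\in V$ such that some $x,y\in Q$ lie in the
same cell of group $j$ and have $x_i\ne y_i$. Let $\Delta(Q):=\sum_j|D_j(Q)|$. We will verify the
following properties, for suitable numbers $H,a>0$ and a suitable function $\phi\ge0$.
\begin{description}
\item[(M1)] Every group always has at most $2H/L$ points.
\item[(M2)] The expected number of edges that have direction in $V$ and lie within a single cell is
$\Omega(|V|H)$.
\item[(M3)] For every fixed $Q$ with $|Q|\le q$ and every $r\ge0$, we have
$\Pr_\Gamma[\Delta(Q)\ge r]\le e^{\phi(q)-r/a}$.
\end{description}

\begin{lemma}\label{lem:far}
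Under (M1) and (M2), with probability $\Omega(1)$ a function $f\sim\Dno$ has $\Omega(\eta H)$
violating edges in direction $s$, and hence $\dist(f)=\Omega(\eta H)$.
\end{lemma}

\begin{proof}
An edge in direction $i\in V$ within the cell $(j,u)$ is violating exactly when $s=i$, $j\in J$ and
$g(j,u)=1$. This has probability $\eta/(2|V|)$. So the number $Y$ of such violating edges has
$\E[Y]=\Omega(\eta H)$ by (M2), while $Y\le2\eta H$ always by (M1). Thus $Y\ge\E[Y]/2$ with
probability $\Omega(1)$. These edges are parallel and hence disjoint, so $\dist(f)\ge Y$.
\end{proof}

\begin{lemma}\label{lem:indist}
Under (M3), the acceptance probabilities of a deterministic adaptive $q$-query $\MQ$-only algorithm
on $\Dyes$ and on $\Dno$ differ by at most $a\eta\,(q+\phi(q)+1)/|V|$.
\end{lemma}

\begin{proof}
The algorithm is a decision tree with at most $2^q$ leaves, and each leaf has a fixed query set.
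Fix $\Gamma$, $s$ and $J$, and call a leaf with query set $Q$ \emph{safe} if
$s\notin\bigcup_{j\in J}D_j(Q)$. For a safe leaf, $x_s$ is constant on the intersection of $Q$ with
each cell of a group in $J$. So the restriction of $f$ to $Q$ has the same distribution over $g$ in
the two cases, and the leaf is reached with the same probability. It remains to bound the
probability that a yes-function leads to an unsafe leaf.

Let $Q^*$ be the set queried on the yes-function. The pair $(\Gamma,Q^*)$ is independent of $(s,J)$,
so this probability is at most $\eta\,\E[\Delta(Q^*)]/|V|$. By (M3) and a union bound over the
leaves, $\Pr[\Delta(Q^*)\ge r]\le\min\{1,e^{q+\phi(q)-r/a}\}$. Integrating gives
$\E[\Delta(Q^*)]\le a(q+\phi(q)+1)$.
\end{proof}

\begin{lemma}\label{lem:reduction}
Under (M1)--(M3), there is a constant $c\in(0,1/2]$ with the following property. If
$\eps N\le c\eta H$ and some $(N,\eps)$-tester makes at most $q$ calls, then
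$q'+\phi(q')=\Omega(|V|/(a\eta))$ for some positive integer $q'=O(q)$.
\end{lemma}

\begin{proof}
For small $c$, Lemma~\ref{lem:far} shows that $f\sim\Dno$ has relative distance more than $\eps$
with probability at least some constant $\zeta>0$. In particular $q\ge1$. Reduce the error of the
tester to $\zeta/8$ by $O(1)$ repetitions. Simulate each sample by querying uniform points of weight
at least $k$ until one satisfies $f$. Each attempt succeeds with probability $\Omega(1)$, so we can
cut the simulation off after $q'=O(q)$ queries at the cost of a further error $\zeta/8$. The
resulting algorithm accepts $\Dyes$ with probability at least $1-\zeta/4$, and $\Dno$ with
probability at most $1-3\zeta/4$. Fix its coins so as to preserve this gap, and apply
Lemma~\ref{lem:indist}.
\end{proof}

\section{An optimal two-sided adaptive lower bound for sparse functions}\label{sec:parity}

In this section we prove the following theorem.

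\begin{theorem}\label{thm:parity}
There is an absolute constant $\eps_1>0$ such that, if $N\le2^n$ and
$2/N\le\eps\le\eps_1\kappa/\log N$, then every $(N,\eps)$-tester makes
$\Omega\big(\frac{\kappa}{\log N}\cdot\frac{\log(\eps N)}{\eps}\big)$ oracle calls.
\end{theorem}

If $N\le2^{\alpha_0n}$ then $\kappa\ge\sqrt{1-\alpha_0}\,\log N$, so this implies
Theorem~\ref{thm:sparse}. If $\eps\ge N^{-0.99}$ then $\log(\eps N)=\Omega(\log N)$, so it also
implies the last sentence of Theorem~\ref{thm:all}.

\subsection{The parity multiplexer}

Let $H:=b_k+b_{k+1}$. By \eqref{eq:layers} and \eqref{eq:params}, $H=\Theta(N\kappa/\log N)$. Let
$L\ge1$ and $2\le m\le n/2$ be integers with $2^m\le H/L$. Put $V:=[m]$ and $\eta:=1/L$, and write
points as $x=(v,z)$ with $v\in\zo^m$ and $z\in\zo^{n-m}$.

Each string $z$ occurs in at most $2^m$ of the $H$ points in layers $k$ and $k+1$. Go through the
strings $z$ in turn, and give each an index $j(z)\in[L]$ that has so far received the fewest of these
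points. Then each index receives at most $H/L+2^m\le2H/L$ points. This assignment is not random.

Draw independent uniform subsets $S_1,\dots,S_L$ of $V$. Call $x=(v,z)$ \emph{active} if
$|x|\in\{k,k+1\}$ and both $|z|$ and $|v_{S_{j(z)}}|$ are even. Define
\[
\Gamma(x):=\begin{cases}
\big(j(z),\,(z,v_{S_{j(z)}})\big)&\text{if $x$ is active,}\\
0^*&\text{if $x$ is not active and }|x|\le k,\\
1^*&\text{if $x$ is not active and }|x|\ge k+1.
\end{cases}
\]

\begin{lemma}\label{lem:parity1}
$\Gamma$ is a multiplexer that satisfies (M1) and (M2).
\end{lemma}

\begin{proof}
Suppose $x\prec y$, $\Gamma(x)\ne0^*$ and $\Gamma(y)\ne1^*$. Then $|x|=k$, $|y|=k+1$, and both points
are active. They differ in a single coordinate $i$. The parity of $|z|$ forces $i\in V$, so the two
points share $z$. The second parity condition then forces $i\notin S_{j(z)}$. Hence
$\Gamma(x)=\Gamma(y)$.

Property (M1) holds by the choice of $j(\cdot)$. For (M2), fix $i\in V$. There are
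$\binom{n-1}k=\Omega(H)$ edges in direction $i$ between the two layers. Fix
$i'\in V\setminus\{i\}$ and $i''\notin V$. Since $n/2\le k\le3n/5$, at least $2/5$ of these edges
have $x_{i'}\ne x_{i''}$, and on those, exchanging the two coordinates changes the parity of $|z|$.
So each parity of $|z|$ occurs on at least $1/5$ of the edges. An edge with $|z|$ even lies within a
cell if $i\notin S_{j(z)}$ and $|v_{S_{j(z)}}|$ is even, which has probability at least $1/4$.
\end{proof}

\begin{lemma}\label{lem:parity2}
Property (M3) holds with $a=4$ and $\phi(q)=q$.
\end{lemma}

\begin{proof}
Let $Q_j$ be the set of points $(v,z)\in Q$ with $j(z)=j$. Go through the pairs
$(j,i)\in[L]\times V$ in a fixed order, tossing a fair coin to decide whether $i\in S_j$. Maintain a
partition of each $Q_j$, in which two points share a class if they agree on all the elements put
into $S_j$ so far. Call the step $(j,i)$ \emph{critical} if coordinate $i$ is non-constant on some
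current class of $Q_j$. Whether a step is critical is determined before its coin is tossed.

Whenever a critical step puts $i$ into $S_j$, the total number of classes increases. So this happens
at most $q$ times. On the other hand, if $i\in D_j(Q)$, then two points of $Q_j$ agree on all of
$S_j$ and differ at $i$, so step $(j,i)$ was critical. Thus $\Delta(Q)\ge r$ implies that there are
at least $\lceil r\rceil$ critical steps, and that at most $q$ of the first $\lceil r\rceil$ of them
add an element. With $X\sim\mathrm{Bin}(\lceil r\rceil,1/2)$, this has probability at most
\[
\Pr[X\le q]\le2^q\,\E[2^{-X}]=2^q(3/4)^{\lceil r\rceil}\le e^{q-r/4}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:parity} and two consequences}

\begin{proof}[Proof of Theorem~\ref{thm:parity}]
With $c$ from Lemma~\ref{lem:reduction}, take $L:=\lfloor cH/(\eps N)\rfloor$. If $\eps_1$ is small
enough, then $L\ge1$ and $L=\Theta(\kappa/(\eps\log N))$. We have $H/L\ge\eps N/c\ge4$, so we may
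take $m:=\min\{\lfloor n/2\rfloor,\lfloor\log(H/L)\rfloor\}$, which is $\Omega(\log(\eps N))$.
Lemmas~\ref{lem:reduction}, \ref{lem:parity1} and~\ref{lem:parity2} now give
$q=\Omega(|V|/\eta)=\Omega(mL)$.
\end{proof}

\begin{remark}
On each of the $\Omega(H)$ edges between the two layers that have direction $s$ and $|z|$ odd, a
no-function increases. So the no-functions of Lemma~\ref{lem:far} also differ from every unate
function in $\Omega(\eta H)$ points. Theorem~\ref{thm:sparse} therefore holds for relative-error
unateness testing as well, which matches the upper bound of \cite{CPP} up to logarithmic factors.
\end{remark}

Hiding the position of the two layers gives a stronger bound against non-adaptive testers. Bounds
of this kind for pair testers go back to \cite{BCGM}; see also \cite{KMS}.

\begin{proposition}\label{prop:nonadaptive}
For some $\eps=\Theta(1/\sqrt n)$, every two-sided non-adaptive $\eps$-tester for monotonicity in
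the standard model makes $\Omega(n^{3/2})$ queries.
\end{proposition}

\begin{proof}
Use the parity multiplexer with $L=1$, $m=\lfloor n/2\rfloor$, and a uniform integer
$k\in[n/2+\sqrt n,\,n/2+2\sqrt n]$. By Lemma~\ref{lem:far}, a no-function has
$\dist(f)=\Omega(2^n/\sqrt n)$ with probability $\Omega(1)$. Consider a fixed set of $q$ queries, of
which $q_k$ lie in layers $k$ and $k+1$. Given $k$, the answers to the other queries are fixed. So by
Lemma~\ref{lem:indist} the distinguishing advantage is $O(\E_k[q_k+1]/n)=O(q/n^{3/2}+1/n)$. A tester,
repeated $O(1)$ times and with its coins suitably fixed, has advantage $\Omega(1)$.
\end{proof}

\section{A two-sided adaptive lower bound for every sparsity}\label{sec:threshold}

It remains to prove Theorem~\ref{thm:all} for $\eps>\eps_1\kappa/\log N$. Two layers may now contain
too few points, so we use all the layers $k,\dots,k+w$, which we call the \emph{band}.

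\subsection{The threshold multiplexer}

Let $H$ be the number of points in the band. By \eqref{eq:layers}, $H=\Theta(N)$. Put $V:=[n]$,
$m:=4\lfloor t/40\rfloor$ and $\theta:=3m/4$. Then $m=\Theta(t)$, $m\le n/100$ and $mw\le n$. Let
$S$ be a uniform $m$-element subset of $[n]$. For a point $x$ of weight $\ell$ in the band, set
\[
p_\ell:=\Pr\big[|x_S|=\theta\big]=\binom\ell\theta\binom{n-\ell}{m-\theta}\Big/\binom nm,
\qquad p:=\max_{k\le\ell\le k+w}p_\ell .
\]

\begin{claim}\label{clm:tail}
We have $p\le e^{-\Omega(m)}$. Every $x$ in the band has $p_{|x|}=\Theta(p)$ and
$\Pr[|x_S|\ge\theta]\le3p$.
\end{claim}

\begin{proof}
In the band we have $n/2\le\ell\le0.61n$, so the first statement is Hoeffding's inequality for
sampling without replacement. Next,
\[
\frac{p_{\ell+1}}{p_\ell}=\frac{\ell+1}{\ell+1-\theta}\cdot\frac{n-\ell-(m-\theta)}{n-\ell}
=e^{\pm O(m/n)},
\]
and $mw\le n$, so all the $p_\ell$ are within a constant factor of each other. Finally, for
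$\theta\le i<m$,
\[
\frac{\Pr[|x_S|=i+1]}{\Pr[|x_S|=i]}=\frac{m-i}{i+1}\cdot\frac{\ell-i}{n-\ell-m+i+1}
\le\frac13\cdot\frac{0.61}{0.38}<\frac23 .
\]
Summing the geometric series gives the last statement.
\end{proof}

Let $L:=\lfloor1/(6p)\rfloor$, so that $L\ge e^{\Omega(\sqrt n)}$. Draw independent uniform
$m$-element sets $S_1,\dots,S_L\subseteq[n]$, and define the non-decreasing integer-valued function
\[
\Phi(x):=\sum_{j\in[L]}\max\big\{0,\ |x_{S_j}|-\theta+1\big\}.
\]
Thus $\Phi(x)=1$ means that $|x_{S_j}|=\theta$ for one index $j$ and $|x_{S_{j'}}|<\theta$ for all
other indices $j'$. Let $\Gamma$ be $0^*$ below the band and $1^*$ above it. In the band, let
\[
\Gamma(x):=\begin{cases}
0^*&\text{if }\Phi(x)=0,\\
(j,x_{S_j})&\text{if }\Phi(x)=1\text{ and }|x_{S_j}|=\theta,\\
1^*&\text{if }\Phi(x)\ge2.
\end{cases}
\]

\begin{lemma}\label{lem:thr1}
$\Gamma$ is a multiplexer that satisfies (M1) and (M2).
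\end{lemma}

\begin{proof}
Suppose $x\prec y$, $\Gamma(x)\ne0^*$ and $\Gamma(y)\ne1^*$. Then both points lie in the band, and
$1\le\Phi(x)\le\Phi(y)\le1$. If $j$ is the index with $|x_{S_j}|=\theta$, then $|y_{S_j}|=\theta$ as
well. Comparable strings of equal weight coincide, so $x_{S_j}=y_{S_j}$ and $\Gamma(x)=\Gamma(y)$.

By symmetry, for every choice of $S_j$ exactly $p_\ell b_\ell$ points of layer $\ell$ have
$|x_{S_j}|=\theta$. So each group has at most $pH\le H/L$ points, which gives (M1).

The band contains $\Omega(nH)$ edges. Such an edge $(x,y)$, with $x\prec y$ and direction $i$, lies
within a cell if for some $j$ we have $|y_{S_j}|=\theta$, $i\notin S_j$, and $|y_{S_{j'}}|<\theta$
for all $j'\ne j$. These events are disjoint for different $j$. By Claim~\ref{clm:tail}, their union
has probability at least
\[
L\cdot p_{|y|}\Big(1-\frac\theta{|y|}\Big)(1-3p)^{L-1}=\Omega(1).
\]
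This gives (M2).
\end{proof}

\begin{lemma}\label{lem:thr2}
Property (M3) holds with $a=4n/m$ and $\phi(q)=2q\ln(q+1)$.
\end{lemma}

\begin{proof}
First fix a point $x$ in the band and a set $D\subseteq[n]$, on which $x$ has $d_1$ ones and $d_0$
zeros. Conditioned on $|x_S|=\theta$, the set $S$ consists of $3m/4$ uniformly chosen ones of $x$
and, independently, $m/4$ uniformly chosen zeros of $x$. Hence
\begin{equation}\label{eq:avoid}
\Pr\big[|x_S|=\theta,\ S\cap D=\emptyset\big]
\le p\Big(1-\frac{d_1}n\Big)^{3m/4}\Big(1-\frac{d_0}n\Big)^{m/4}\le p\,e^{-m|D|/(4n)}.
\end{equation}

The \emph{type} of $Q$ under $\Gamma$ records which points of $Q$ lie in cells, which of these share
a group, and which share a cell. It does not record the names of the groups or cells. A type can be
described by giving each point either a blank or a pair in $[q]^2$, so there are at most
$(q+1)^{2q}$ types.

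Fix a type. It determines the nonempty intersections $Q_1,\dots,Q_d$ of $Q$ with groups. For each
$i\in[d]$, it also determines the set $D^i$ of coordinates on which two points of $Q_i$ in a common
cell differ. So it determines $\Delta(Q)=\sum_i|D^i|$. Pick $x^i\in Q_i$ for each $i$. Points in a
common cell of group $j$ agree on $S_j$. So if this type occurs, there are \emph{distinct} indices
$j_1,\dots,j_d$ such that
\[
|x^i_{S_{j_i}}|=\theta\quad\text{and}\quad S_{j_i}\cap D^i=\emptyset\qquad\text{for all }i\in[d].
\]
By independence, \eqref{eq:avoid} and a union bound over the indices, the type has probability at
most
\[
(Lp)^d\exp\Big(-\frac m{4n}\sum_i|D^i|\Big)\le\exp\Big(-\frac1a\sum_i|D^i|\Big).
\]
Summing over the types with $\sum_i|D^i|\ge r$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:all}}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
By Theorem~\ref{thm:parity}, we may assume $\eps>\eps_1\kappa/\log N$. By \eqref{eq:params} this
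means $\eps=\Omega(t/n)$, so $1/L=O(\eps)$ and $m/\eps=O(n)$. Let $\eta$ be the least multiple of
$1/L$ with $\eps N\le c\eta H$, where $c$ is from Lemma~\ref{lem:reduction}. Since $H=\Theta(N)$, we
have $\eta=O(\eps)$, and $\eta\le1$ if $\eps_0$ is small enough. By Lemmas~\ref{lem:reduction},
\ref{lem:thr1} and~\ref{lem:thr2}, an $(N,\eps)$-tester that makes $q$ calls satisfies
\[
q\log(q+1)=\Omega\Big(\frac{n}{a\eta}\Big)=\Omega\Big(\frac m\eps\Big).
\]
Since $m/\eps=O(n)$, this gives $q=\Omega(m/(\eps\log n))=\Omega(\kappa/(\eps\log\log N))$.
\end{proof}

Finally, a standard-model $\eps$-tester is in particular a $(2^n,C_0\eps)$-tester, and
$\kappa(n,2^n)=\sqrt n$. So the lower bounds in Corollary~\ref{cor:standard} follow from
Theorem~\ref{thm:all}.

\end{document}
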